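# Optimal Adaptive Evaluation of Formulas from Noisy Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper gives an adaptive procedure for computing a function of $n$ bits when each reading of a bit may be wrong with constant probability. Repeating every reading costs order $n\log n$ queries. It has been known since the early 1990s that order $n$ suffices for OR, and hence for read-once formulas of bounded depth. The procedure, called Graded Adaptive Sense and Check (GASC), removes the restriction on depth. It evaluates any formula with $L$ leaves and $n$ variables, with error probability $\delta$, using $O(n\log(L/(n\delta)))$ queries. This is optimal for $n\le L\le n^2$. The same bound holds for every function, total or partial, with $L$ replaced by $n$ plus the certificate game complexity, and in that form the leading constant is optimal too. As an application, any game tree with $n$ stochastic leaves can be solved to accuracy $\epsilon$ with $O(n\epsilon^{-2}\log(1/\delta))$ samples. The procedure's allocation of sensing effort resembles the one that Malloy and Nowak introduced for adaptive compressed sensing.

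## I. Introduction

Many computations start from observations that cannot be fully trusted, such as sensor readings, simulated games or the outputs of randomized subroutines. The usual remedy is to repeat each of the $n$ observations about $\log n$ times, so that all of them are likely to be correct at once.

Whether this factor is needed depends on the function. Feige, Raghavan, Peleg and Upfal [2] showed that it is needed for parity and majority but not for OR, and they asked what happens for general functions. General lower bounds have since been found [7], [8]. Upper bounds have remained confined to special classes. Formulas are a basic case: the algorithm for OR can be applied gate by gate, but each level loses a constant factor, so this only helps for shallow formulas.

Can every formula be evaluated with a number of noisy queries proportional to its size? The first contribution of this paper is to show that it can, and that a variable occurring $k$ times adds only order $1+\log k$ to the cost. The second is an upper bound for arbitrary functions, which contains the known bounds for OR, threshold functions and functions with short certificates.

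Our schedule of steps parallels that of the CASS procedure of Malloy and Nowak [1]. CASS does not make all of its tests equally reliable. Its error exponent grows linearly with the step number, so the error probabilities form a geometric series. The extra reliability is affordable because later steps involve fewer coordinates. A formula offers no nested sequence of shrinking sets, since one corrected bit can change which other bits matter. We therefore give each variable its own sequence of steps, and let a certificate for the current best guess decide which variables advance.

The results have limits. They do not determine the noisy query complexity of every individual function, and that part of the question in [2] remains open. The paper is theoretical and reports no simulations.

### A. Problem Setup and Background

An unknown input $y\in\{0,1\}^n$ is observed through queries. A query names an index $i$ and returns $y_i$, flipped with probability at most $p$. Here $p\in(0,1/2)$ is a known constant and the flips are independent. Queries may be repeated and may depend on earlier answers. The goal is to output $f(y)$ with error probability at most $\delta\le 1/3$.

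Table I compares the earlier bounds known to us with those proved here. In it, $\sigma$ is the sensitivity of $f$, and $C_0,C_1$ are its certificate complexities.

**Table I. Number of noisy queries or samples**

| Problem | Earlier bound | This paper |
|---|---|---|
| Read-once formula, any depth | $O(n\log(n/\delta))$ | $O(n+\sigma\log(1/\delta))$ |
| Formula with $L$ leaves, any depth | $O(n\log(n/\delta))$ | $O(n\log(L/(n\delta)))$ |
| Total Boolean function | $O(n\log(\min\{C_0,C_1\}/\delta))$ [3] | $O(n\log((1+C_0C_1/n)/\delta))$ |
| Game tree with $n$ leaves | $O(n\epsilon^{-2}\log(n/\delta))$ | $O(n\epsilon^{-2}\log(1/\delta))$ |

### B. Main Results and Contributions

For a formula in which variable $i$ occurs $k_i$ times, GASC uses
$$O\Big(n+\sum_{i=1}^n\log k_i+c\log\frac1\delta\Big)$$
queries, where $c\le n$ is the largest number of variables in a proof tree. The procedure is deterministic, and the bound holds on every run. For each read-once formula, no deterministic procedure does better by more than a constant factor.

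For an arbitrary function with certificate game complexity $G$, the number of queries is $O(G\log(1/\delta))$. It is also at most
$$(1+o(1))\,\frac nD\log\frac{1+G/n}{\delta}+O(n),\qquad D=(1-2p)\log\frac{1-p}{p}.$$
The constant $1/D$ cannot be reduced anywhere in the range $n\le G\le n^2$.

### C. Prior Work

The bound $\Theta(n\log(k/\delta))$ for the threshold function with threshold $k\le(n+1)/2$ is from [2]. Linear bounds for bounded-depth formulas follow by composition; see [2] and Newman [4]. The closest general upper bound is that of Kenyon and King [3], shown in Table I. When $C_0=C_1=\sqrt n$, their bound is of order $n\log n$ and ours is linear.

The constant $1/D$ was obtained for OR by Zhu et al. [5], and for threshold functions by Wang et al. [6] and Gu, Li and Xu [7]. The last paper also shows that every function of linear total influence needs $\Omega(n\log n)$ queries. The same authors later gave a general lower bound in terms of degrees in subgraphs of the hypercube [8].

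Two ingredients come from noiseless complexity theory. Certificate games were introduced by Chakraborty et al. [9], who showed that $O(G)$ noiseless queries suffice for a zero-error randomized algorithm for a total function. That argument builds on Jain et al. [10]. It queries according to the weights of a candidate input and measures progress with the weights of the true input. We use the same accounting. The inequality $G\le L$ follows from work of Laplante, Lee and Szegedy [11], and our proof of it follows the path of the Karchmer–Wigderson game [12]. What is new here is the combination of these weights with a graded allocation like that of [1], which makes the accounting survive noise.

### D. Notation

Logarithms are natural, and $\mathrm I\{\cdot\}$ is the indicator function. Constants in asymptotic notation depend only on $p$. The letter $y$ denotes the true input, $z$ the current estimate and $x$ an arbitrary input. The sensitivity $\sigma(f)$ is the maximum, over $x$, of the number of single-bit changes to $x$ that change $f$.

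## II. Problem Details

The $j$th answer about variable $i$ is wrong with an unknown probability $p_{ij}\le p$, independently of all other answers. We use two measures of cost.

- $Q_\delta(f)$ is the least $m$ such that a deterministic procedure makes at most $m$ queries on every run, and errs with probability at most $\delta$ for every input and all rates $p_{ij}\le p$.
- $Q^*_\delta(f)$ is the least expected number of queries, on the worst input, of a randomized procedure that errs with probability at most $\delta$ when all rates equal $p$.

Since $Q^*_\delta\le Q_\delta$, an upper bound on $Q_\delta$ or a lower bound on $Q^*_\delta$ applies to both.

A *formula* is a rooted tree of AND and OR gates, each with at least two children, whose leaves are variables or negated variables. Variable $i$ labels $k_i\ge1$ leaves, and the size is $L=\sum_i k_i$. The formula is *read-once* if every $k_i=1$.

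Call a gate *full for $x$* if it is an AND gate and $f(x)=1$, or an OR gate and $f(x)=0$. The *proof tree* $P_x$ is grown from the root. At a full gate it keeps all children. At any other gate it keeps the first child whose value on $x$ is $f(x)$. Thus every node of $P_x$ has value $f(x)$ on $x$. Let $V_x$ be the set of variables at the leaves of $P_x$, and let $c=\max_x|V_x|$.

Now let $f$ be any nonconstant function on a set $\mathcal X\subseteq\{0,1\}^n$, with any range. Its *certificate game complexity* (the private-coin version in [9]) is the least $G$ for which there are probability distributions $\pi_x$ on $\{1,\dots,n\}$, one for each $x\in\mathcal X$, with
$$\sum_{i:\,x_i\ne x'_i}\pi_x(i)\pi_{x'}(i)\ge\frac1G\qquad\text{whenever }f(x)\ne f(x').\tag{1}$$

Uniform distributions give $G\le n^2$, and Lemma 3 below gives $G\le L$. For a total Boolean function, let $C_b$ be the least number such that every input with value $b$ has at most $C_b$ bits that force this value. A set of bits forcing $0$ must contradict a set forcing $1$. Uniform distributions on these sets therefore give $G\le C_0C_1$.

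## III. Graded Adaptive Sense and Check

GASC keeps an estimate of every bit and a tentative value of the function. It distributes credit among the variables that support this value. Each unit of credit moves a variable one step forward, and each step reduces its error bound by a constant factor. The output is the value that was held for the longest time.

### A. The GASC Procedure

Variable $i$ has an integer starting level $h_i\ge0$, a credit $W_i\ge0$ and a step number $s_i=\lfloor W_i\rfloor$. Let $S_i$ be the number of answers $1$ minus the number of answers $0$ received about it. Its estimate is $z_i=\mathrm I\{S_i>0\}$.

There are two ways to sense a variable. Each has a parameter $r\in(0,1)$, the factor by which a step reduces the error bound.

- **Fixed rule.** Query $i$ until it has been queried $h_i+s_i$ times in total. Here $r=2\sqrt{p(1-p)}$.
- **Sequential rule.** Query $i$ until $|S_i|=h_i+s_i$. Here $r=p/(1-p)$.

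We write $\lambda=\log(1/r)$ for the rule in use. The sequential rule is Wald's test, and it is needed only for the sharp constant.

A *guide* maps the state $(z,s)$ to a tentative value $v$ and rates $a_1,\dots,a_n\ge0$ with $\sum_i a_i\le1$. For a formula, $v=f(z)$, and the rates are spread over the proof tree $P_z$. The guides are specified in Appendices B and C.

> **Algorithm 1: GASC**
>
> **Input:** a guide, a sensing rule, levels $h_1,\dots,h_n$, and a horizon $T>0$.
>
> **Initialize:** $t=0$, and $S_i=W_i=s_i=0$ for all $i$.
>
> **While** $t<T$:
> 1. Apply the sensing rule to each variable and update $z$.
> 2. Obtain $(v,a)$ from the guide.
> 3. Set $\Delta=\min\{T-t,\ \min_{i:\,a_i>0}(s_i+1-W_i)/a_i\}$.
> 4. Give $\Delta$ votes to $v$.
> 5. Set $t\leftarrow t+\Delta$, and for all $i$ set $W_i\leftarrow W_i+\Delta a_i$ and $s_i\leftarrow\lfloor W_i\rfloor$.
>
> **Output:** the value with the most votes.

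Every pass except possibly the last advances some variable, and $\sum_i s_i\le T$. Hence there are at most $T+1$ passes. Under the fixed rule, the number of queries never exceeds
$$H=T+\sum_i h_i.\tag{2}$$

### B. Theoretical Guarantees

Theorem 1 treats formulas, Theorem 2 treats arbitrary functions, and Theorem 3 gives matching lower bounds.

**Theorem 1.** *Let $f$ be computed by a formula in which variable $i$ occurs $k_i$ times and every proof tree has at most $c$ variables. Then*
$$Q_\delta(f)=O\Big(n+\sum_i\log k_i+c\log\frac1\delta\Big).$$

*Proof.* See Appendix B.

**Theorem 2.** *Every nonconstant function $f$ on $\mathcal X\subseteq\{0,1\}^n$ with certificate game complexity $G$ satisfies $Q_\delta(f)=O(G\log(1/\delta))$ and*
$$Q_\delta(f)\le\big(1+O(n^{-1/2})\big)\frac nD\log\frac{1+G/n}{\delta}+O(n).$$

*Proof.* See Appendix C.

**Theorem 3.**

1. *Every read-once formula on $n$ variables has $Q_\delta(f)=\Theta(n+\sigma(f)\log(1/\delta))$.*
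2. *For $n\le L\le n^2$, the maximum of $Q_\delta$ over functions of $n$ bits that have formulas of size at most $L$ is $\Theta(n\log(L/(n\delta)))$.*
3. *For $n\le g\le n^2$, as $n\to\infty$ and $\delta\to0$, the maximum of $Q_\delta$ over functions of $n$ bits with $G\le g$ is $(1\pm o(1))(n/D)\log(g/(n\delta))$.*

*Parts 2 and 3 also hold for $Q^*_\delta$.*

*Proof.* See Appendix D.

### C. Discussion

GASC does not try to make the whole estimate correct. On a read-once formula, a constant fraction of the bits of $z$ may be wrong throughout the run. The analysis instead bounds the total time during which the *value* is wrong. At such times, credit flows to a wrong bit that matters for the true input. The geometric decay of the error probabilities limits how much credit a bit can absorb while it is wrong.

Independent runs of a bounded-error subroutine fit the noise model. A read-once formula of $n$ such subroutines can therefore be evaluated with $O(n)$ calls, at any depth. Setting all noise rates to zero in Theorem 2 shows that ordinary deterministic query complexity is $O(G)$, which derandomizes the bound of [9].

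Support recovery is another special case. Let $f$ be the identity on strings of weight $k$. Let $\pi_x$ spread half of its mass over the support of $x$ and half over all indices. Then $G\le4kn$, so Theorem 2 gives the familiar replacement of $\log n$ by $\log k$ in adaptive sensing.

The lower bound $n$ in part 1 of Theorem 3 is specific to deterministic procedures. Randomized procedures can skip most leaves of some formulas, such as the complete binary AND–OR tree [17].

For formulas, each pass takes $O(L)$ arithmetic operations. The guide for general functions searches over $\mathcal X$, and we make no claim about its running time.

## IV. Game Trees with Stochastic Leaves

Consider a rooted tree whose internal nodes are labeled max or min. Each of its $n$ leaves supplies independent samples in $[0,1]$ from a distribution with unknown mean $\mu_i$. The values of the nodes are obtained by applying the labels to these means. Let $V$ be the value of the root.

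At depth one this is best-arm identification. There, median elimination [13] finds an $\epsilon$-optimal arm with $O(n\epsilon^{-2}\log(1/\delta))$ samples, and this is optimal for small $\epsilon$ and $\delta$ [14]. For general trees, the guarantees in [15], [16] adapt to the gaps between values, but contain $\log(n/\delta)$ from a union bound over the leaves. The next theorem shows that no tree is harder, in the worst case, than one of depth one.

**Theorem 4.** *For every such tree and every $\epsilon\in(0,1)$, there is a procedure using $O(n\epsilon^{-2}\log(1/\delta))$ samples that, with probability at least $1-\delta$, estimates $V$ to within $\epsilon$ and returns a child of the root whose value is within $\epsilon$ of $V$. The implied constant is absolute.*

*Proof.* See Appendix E.

## V. Conclusion

A graded allocation of queries, steered by certificates, evaluates formulas of any depth with linearly many noisy queries. It gives the optimal worst-case dependence on formula size, number of variables and error probability. It also gives an upper bound for all functions with an optimal leading constant.

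Two questions remain. One is to characterize $Q^*_\delta(f)$ for every individual function. The other is whether, for every read-once formula, $Q^*_{1/3}(f)$ is within a constant factor of the noiseless randomized query complexity.

## Appendix A

This appendix proves two facts about Algorithm 1. Regard $z,s,a,v$ as piecewise constant functions of $t\in[0,T)$, taking during each pass the values they have at line 2. Let $\tau$ be the total time during which $v(t)\ne f(y)$. The output is correct if $\tau<T/2$.

A variable receives at most one unit of credit at each step. Thus, for all $i$ and all integers $j\ge0$,
$$\int_0^T a_i(t)\,\mathrm I\{s_i(t)=j\}\,dt\le1.\tag{3}$$

**Lemma 1.** *Under either rule there are independent random variables $Z_i\ge0$ such that $\mathbb P(Z_i\ge j)\le r^j$ for all integers $j\ge0$, and*
$$z_i(t)\ne y_i\quad\Longrightarrow\quad Z_i\ge h_i+s_i(t).$$
*The tail bound for $Z_i$ uses the noise assumption only for variable $i$.*

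*Proof.* Draw in advance an infinite sequence of answers about each variable. Let $X_i(j)$ be the number of wrong answers minus the number of right ones among the first $j$ answers about $i$.

For the fixed rule, let $Z_i=\sup\{j\ge0:X_i(j)\ge0\}$. A wrong estimate after $j$ answers forces $X_i(j)\ge0$, which gives the implication. Put $\beta=\sqrt{(1-p)/p}$. For $q\le p$ we have $q\beta+(1-q)/\beta\le r$. So $\beta^{X_i(j)}r^{-j}$ is a nonnegative supermartingale starting at $1$. If $Z_i\ge j$, it reaches at least $r^{-j}$. By the maximal inequality this has probability at most $r^j$.

For the sequential rule, let $Z_i=\sup_{j\ge0}X_i(j)$. A wrong estimate with $|S_i|=h_i+s_i$ forces $X_i=h_i+s_i$. For $q\le p$ we have $q/r+(1-q)r\le1$. So $r^{-X_i(j)}$ is a nonnegative supermartingale, and the tail bound follows in the same way. ∎

Let $E_i$ be the number of integers $j\ge0$ with $Z_i\ge h_i+j$. Lemma 1 and (3) give
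$$\int_0^T a_i(t)\,\mathrm I\{z_i(t)\ne y_i\}\,dt\le E_i,\qquad \mathbb P(E_i\ge j)\le r^{h_i+j-1}\quad(j\ge1).\tag{4}$$

**Lemma 2.** *Let $\gamma=1-2p$ and $u=\log(2/\delta)$, and let $H$ be as in (2). Under the sequential rule, the probability of making more than*
$$m=\Big\lceil\big(\sqrt{H/\gamma}+\sqrt{2u}/\gamma\big)^2\Big\rceil$$
*queries is at most $\delta/2$.*

*Proof.* Score each answer $+1$ if it is right and $-1$ if it is wrong. If the procedure halts, continue with scores $+1$. Each score has conditional mean at least $\gamma$ given the past.

While the procedure runs, the total score is at most $\sum_i|S_i|\le\sum_i(h_i+s_i)\le H$. So if there are more than $m$ queries, the first $m$ scores sum to at most $H$. The choice of $m$ gives
$$\gamma m-\sqrt{2um}=\sqrt m\,\big(\gamma\sqrt m-\sqrt{2u}\big)\ge H.$$
By the Azuma–Hoeffding inequality, the probability is at most $e^{-u}=\delta/2$. ∎

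## Appendix B

We first prove a weighted form of the inequality of [11].

**Lemma 3.** *Give every leaf labeled by variable $i$ a mass $m_i>0$, and let $M$ be the total mass. There are distributions $\pi_x$, supported on $V_x$, such that whenever $f(x)\ne f(x')$, some $i\in V_x\cap V_{x'}$ satisfies*
$$x_i\ne x'_i\qquad\text{and}\qquad\pi_x(i)\pi_{x'}(i)\ge m_i/M.$$
*In particular, unit masses give $G\le L$.*

*Proof.* The mass of a node is the total mass of the leaves below it. Send a unit flow from the root through $P_x$. At a full gate, split it among the children in proportion to their masses. At any other gate, send all of it to the child that is kept. Let $\pi_x(i)$ be the flow that reaches leaves labeled by $i$.

Suppose $f(x)\ne f(x')$. Every gate is full for exactly one of the two inputs. Starting at the root, repeatedly move to the child kept by the input for which the gate is not full. This path stays in both proof trees.

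Each move multiplies the product of the two flows by the ratio of the child's mass to the parent's. The path therefore ends at a leaf, labeled by some $i$, where the product is $m_i/M$. This leaf has value $f(x)$ on $x$ and $f(x')$ on $x'$, so $x_i\ne x'_i$. ∎

*Proof of Theorem 1.* Apply Lemma 3 with $m_i=1/k_i$, so that $M=n$. Use the fixed rule with
$$h_i=\Big\lceil\frac{\log k_i}{\lambda}\Big\rceil,\qquad T=\frac8\lambda\Big(\frac n{\sqrt r}+c\log\frac1\delta\Big),$$
and the guide
$$v=f(z),\qquad a_i=\frac{\pi_z(i)}2+\frac{\mathrm I\{i\in V_z\}}{2c}.$$
The rates sum to at most $1$, and (2) gives the stated number of queries.

To bound the error, define
$$w_i=2\min\{nk_i\pi_y(i),\,c\},\qquad i\in V_y.$$
These weights depend only on the true input.

Suppose $f(z)\ne f(y)$. Lemma 3 gives $i\in V_z\cap V_y$ with $z_i\ne y_i$ and $nk_i\pi_z(i)\pi_y(i)\ge1$. Since $a_i\ge\pi_z(i)/2$ and $a_i\ge1/(2c)$, we have $a_iw_i\ge1$ whichever term attains the minimum. Hence, at all times,
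$$\mathrm I\{v(t)\ne f(y)\}\le\sum_{i\in V_y}w_i\,a_i(t)\,\mathrm I\{z_i(t)\ne y_i\}.$$
Integrating and using (4),
$$\tau\le\sum_{i\in V_y}w_iE_i.\tag{5}$$

The tail bound in (4) gives
$$\mathbb E\big[e^{\lambda E_i/2}\big]-1\le\sum_{j\ge1}\big(r^{-j/2}-r^{-(j-1)/2}\big)\,r^{h_i+j-1}=r^{h_i-1/2}\le\frac1{k_i\sqrt r}.$$
By convexity, $e^{\alpha X}\le1+\alpha(e^X-1)$ for $\alpha\in[0,1]$. Take $\alpha=w_i/(2c)$ and $X=\lambda E_i/2$. The $E_i$ are independent and $\sum_i w_i/k_i\le2n$, so (5) yields
$$\mathbb E\Big[\exp\frac{\lambda\tau}{4c}\Big]\le\prod_{i\in V_y}\Big(1+\frac{w_i}{2ck_i\sqrt r}\Big)\le\exp\frac{n}{c\sqrt r}.$$
By Markov's inequality,
$$\mathbb P(\tau\ge T/2)\le\exp\Big(\frac n{c\sqrt r}-\frac{\lambda T}{8c}\Big)=\delta.\qquad∎$$

**Remark.** This proof uses the noise assumption only for variables in $V_y$. The bound on the number of queries does not use it at all.

## Appendix C

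*Proof of Theorem 2.* Fix distributions satisfying (1). The estimate $z$ may lie outside $\mathcal X$, so the guide selects a valid input that does not disagree too strongly with it.

Give all variables the same starting level $h$. For a parameter $\kappa>0$, put
$$b=\frac1{1-\sqrt r},\qquad\psi_j=\kappa r^{-j/2},\qquad T=\frac{8bG}{\kappa}.$$
In state $(z,s)$, define the penalty of $x\in\mathcal X$ by
$$\Phi(x)=\sum_i\pi_x(i)\,\psi_{s_i}\,\mathrm I\{x_i\ne z_i\}.$$
The guide takes the first $x\in\mathcal X$ with $\Phi(x)\le1$ and returns
$$v=f(x),\qquad a_i=\frac{\pi_x(i)}2\big(1+\psi_{s_i}\mathrm I\{x_i\ne z_i\}\big).$$
These rates sum to $(1+\Phi(x))/2\le1$. If no such $x$ exists, the guide returns $a=0$ and an arbitrary value.

*The good event.* Define
$$\Psi=\sum_i\pi_y(i)\sum_{j\ge0}\psi_j\,\mathrm I\{Z_i\ge h+j\}.$$
Lemma 1 gives $\mathbb E\Psi\le\kappa r^h\sum_{j\ge0}r^{j/2}$, so
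$$\mathbb P(\Psi>1)\le\kappa b\,r^h.\tag{6}$$

We claim that the output is correct whenever $\Psi\le1$. On this event, Lemma 1 gives $\Phi(y)\le\Psi\le1$ at all times, so the guide always finds an input $x(t)$. Since $\psi_j\ge\kappa$, we also have $\sum_i\pi_y(i)E_i\le1/\kappa$.

Suppose $x_i(t)\ne y_i$. Then $z_i(t)$ differs from one of these two bits.

- If $z_i(t)\ne y_i$, use $\pi_{x(t)}(i)\le2a_i(t)$.
- If $z_i(t)\ne x_i(t)$, use $\pi_{x(t)}(i)\le2a_i(t)/\psi_{s_i(t)}$.

Applying (4) in the first case and (3) in the second,
$$\int_0^T\pi_{x(t)}(i)\,\mathrm I\{x_i(t)\ne y_i\}\,dt\le2E_i+2\sum_{j\ge0}\frac1{\psi_j}=2E_i+\frac{2b}\kappa.$$
Multiply by $G\pi_y(i)$ and sum over $i$. By (1), the left side becomes at least $\tau$. As $b>1$,
$$\tau\le\frac{2G(1+b)}\kappa<\frac T2.$$
This proves the claim, so (6) bounds the error probability.

*First bound.* Use the fixed rule with $h=0$ and $\kappa=1/(3b)$. The error is at most $1/3$, and there are at most $24b^2G$ queries. Repeat $O(\log(1/\delta))$ times with fresh answers and return the most frequent output. Given the earlier runs, each run errs with probability at most $1/3$. The Azuma–Hoeffding inequality then bounds the overall error by $\delta$.

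*Second bound.* Use the sequential rule with
$$\kappa=1+G/n,\qquad h=\big\lceil\lambda^{-1}\log(2b\kappa/\delta)\big\rceil.$$
Then (6) is at most $\delta/2$, and $T\le8bn$. Stop with an arbitrary output if the number of queries would exceed the value $m$ in Lemma 2. The total error is at most $\delta$.

Put $\Lambda=n\log(\kappa/\delta)$. Then $H=\Lambda/\lambda+O(n)=O(\Lambda)$ and $u=O(\Lambda/n)$. Since $\gamma\lambda=D$,
$$m\le\frac H\gamma+O\big(\sqrt{Hu}+u\big)\le\frac\Lambda D+O\Big(n+\frac\Lambda{\sqrt n}\Big).\qquad∎$$

## Appendix D

We use two published lower bounds.

- **(P)** Parity on $k$ bits has $Q^*_{1/3}=\Omega(k\log k)$ [2], [7].
- **(T)** For $1\le k\le(n+1)/2$ and $\delta=o(1)$, deciding whether at least $k$ of $n$ bits equal $1$ has $Q^*_\delta\ge(1-o(1))(n/D)\log(k/\delta)$ [7].

We also use the standard inequality
$$Q^*_\delta(f)\ge\frac{\sigma(f)}{6D}\log\frac1\delta.\tag{7}$$
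To see it, take an input $y$ with $\sigma(f)$ sensitive bits, and let $N_i$ count the queries to one of them. The Kullback–Leibler divergence between the transcripts on $y$ and on $y$ with that bit flipped is $D\,\mathbb E_yN_i$. By data processing, as in [18, Lemma 1], it is at least
$$(1-2\delta)\log\frac{1-\delta}\delta\ge\frac16\log\frac1\delta.$$
Summing over the sensitive bits gives (7).

*Proof of Theorem 3.*

*Part 1.* We first show that $c=\sigma(f)$. The bits in $V_x$ force the value $f(x)$, so $\sigma(f)\le c$. Conversely, give the leaves of $P_x$ the value $f(x)$ and all other leaves the opposite value. This is possible because the formula is read-once. Every subformula disjoint from $P_x$ then has the opposite value. Flipping any leaf of $P_x$ therefore flips every gate above it, so $\sigma(f)\ge|V_x|$.

Theorem 1 now gives the upper bound. By (7), it remains to show that $Q_\delta(f)\ge n$. When all rates are zero, a deterministic procedure is an ordinary decision tree that is correct on every input. A decision tree of depth less than $n$ accepts an even number of inputs.

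A read-once formula, however, has an odd number of satisfying assignments and an odd number of falsifying ones. This follows by induction: an AND gate multiplies the first counts, an OR gate multiplies the second, and the two counts always have an even sum.

*Part 2.* The upper bound follows from Theorem 2 and $G\le L$.

For the lower bound, let $k$ be the largest power of two with $k\le L/n$, and let $B=\lfloor n/k\rfloor$. Let $f$ be the OR of the parities of $B$ disjoint blocks of $k$ bits. Parity on $k$ bits has a formula of size $k^2$, so $f$ has one of size $Bk^2\le L$. Also $\sigma(f)=Bk\ge n/2$, so (7) gives $Q^*_\delta(f)=\Omega(n\log(1/\delta))$.

It remains to prove the bound $\Omega(n\log k)$. We use a standard embedding argument (compare [19]). Suppose a procedure computes $f$ with error at most $1/3$ and at most $q$ expected queries.

Given $x\in\{0,1\}^k$, choose a uniform block $J$ and independent uniform even-weight strings $e_1,\dots,e_B$. Run the procedure on the input whose block $J$ is $x\oplus e_J$ and whose other blocks are the $e_j$. Simulate the noisy answers outside block $J$. If the procedure attempts more than $12q/B$ queries in block $J$, stop and report odd parity. Otherwise report odd parity exactly when it outputs $1$.

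If $x$ is odd, the error is at most $1/3$. If $x$ is even, the constructed input is independent of $J$. Without stopping, block $J$ then receives at most $q/B$ queries in expectation. By Markov's inequality, the error is at most $1/3+1/12<1/2$.

A constant number of repetitions computes parity with error at most $1/3$ and $O(q/B)$ queries. By (P), $q=\Omega(Bk\log k)=\Omega(n\log k)$. Since $L/n<2k$, the two lower bounds together give the claim.

*Part 3.* The upper bound follows from Theorem 2. For the lower bound, let
$$k=\min\{\lfloor g/n\rfloor,\ \lfloor(n+1)/2\rfloor\},$$
so that $k\ge g/(2n)$. The function in (T) has $G\le C_0C_1=k(n-k+1)\le g$. As $\delta\to0$, we have $\log(k/\delta)\ge(1-o(1))\log(g/(n\delta))$, and (T) completes the proof. ∎

## Appendix E

*Proof of Theorem 4.* It suffices to treat the two tasks separately, since $\delta$ can be halved.

*A threshold test.* Fix $\theta$ and $\eta\in(0,1]$. Replace max by OR and min by AND, and contract nodes with one child, to obtain a read-once formula $f$. Answer a query to leaf $i$ by comparing the average of $\lceil\eta^{-2}\rceil$ fresh samples with $\theta$. If $|\mu_i-\theta|\ge\eta$, Hoeffding's inequality shows that the answer is on the correct side with probability at least $3/4$. Run the procedure of Theorem 1 with $p=1/4$ and error parameter $\delta'$.

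- If $V\ge\theta+\eta$, set $y_i=\mathrm I\{\mu_i\ge\theta+\eta\}$. Then $f(y)=1$, and every $i\in V_y$ has $\mu_i\ge\theta+\eta$.
- If $V\le\theta-\eta$, set $y_i=\mathrm I\{\mu_i>\theta-\eta\}$. Then $f(y)=0$, and every $i\in V_y$ has $\mu_i\le\theta-\eta$.

By the remark in Appendix B, the test distinguishes these two cases with error at most $\delta'$. It always uses $O(n\eta^{-2}\log(1/\delta'))$ samples.

*Estimating the value.* Let $J$ be the least integer with $(3/4)^J\le\epsilon$. Start with the interval $[0,1]$. In round $j=0,\dots,J-1$, the interval has length $(3/4)^j$. Test its midpoint, with $\eta$ equal to a quarter of its length and $\delta'=\delta2^{j-J}$. Discard the lowest quarter on output $1$ and the highest quarter on output $0$.

With probability at least $1-\delta$, the final interval contains $V$. Indexing the rounds by $l=J-j$, the number of samples is
$$O\Big(\frac n{\epsilon^2}\sum_{l\ge1}\Big(\frac9{16}\Big)^{l}\Big(l+\log\frac1\delta\Big)\Big)=O\Big(\frac n{\epsilon^2}\log\frac1\delta\Big).$$

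*Choosing a move.* By symmetry, assume the root is a max node. We use the accuracy schedule of median elimination [13]. Maintain a list of children of the root, and stop when only one remains.

In round $j=0,1,\dots$, split the list into a left group, one middle child and a right group, so that each outer group contains at most half of the remaining leaves. Estimate the largest value in each nonempty part to within $\epsilon_j=(\epsilon/8)(3/4)^j$, with error probability $\delta2^{-j}/6$. Keep the part with the largest estimate.

With probability at least $1-\delta$ all estimates are accurate, and the total loss is then at most $\sum_j2\epsilon_j=\epsilon$. If round $j$ takes place, at most $n2^{-j}$ leaves remain. The number of samples is therefore
$$O\Big(\frac n{\epsilon^2}\sum_{j\ge0}\Big(\frac89\Big)^j\Big(j+\log\frac1\delta\Big)\Big)=O\Big(\frac n{\epsilon^2}\log\frac1\delta\Big).\qquad∎$$
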